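\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\def\om{\omega}\def\f{\varphi}\def\dc{dd^c}\def\C{\mathbb C}
\def\KE{\mathrm{KE}}\def\FS{\omega_{\mathrm{FS}}}
\def\A{\mathcal A}\def\B{\mathcal B}\def\e{\varepsilon}

\begin{document}
\title{Limits of Chern-Ricci flows on minimal threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the limit of the distance functions of the normalized Chern-Ricci flow on a smooth projective minimal threefold of general type. It is the K\"ahler-Einstein distance of the canonical model, modified along the singular curves by the torsion of the initial metric. Curves of type $A_1$ are unaffected, curves of type $A_2$ acquire an explicit Finsler metric, and all other curves are contracted if the initial metric is generic. When the K\"ahler-Einstein potential is H\"older continuous, for instance when the canonical model is an orbifold, we obtain Gromov-Hausdorff convergence. In that case the Tosatti-Weinkove conjecture holds for all initial metrics if and only if every singular curve has type $A_1$.
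\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Chern-Ricci flow deforms a Hermitian metric $\om_0$ on a compact complex $n$-fold by
\[
\partial_t\om=-\mathrm{Ric}(\om),\qquad \mathrm{Ric}(\om)=-\dc\log\om^n,\qquad \om(0)=\om_0 .
\]
It goes back to Gill \cite{G11} and Tosatti-Weinkove \cite{TW15}, and it is the K\"ahler-Ricci flow when $\om_0$ is closed. A guiding hope is that it performs the analytic minimal model program of Song and Tian \cite{ST} from any Hermitian metric. With this in view, Dang \cite{D} extended the parabolic pluripotential theory of \cite{GLZ} and constructed the flow on log terminal varieties. We study the last stage of the program, the convergence to the canonical model.

Let $X$ be a projective manifold with $K_X$ nef and big. Let $f:X\to Y$ be its canonical model, and $\om_\KE$ the K\"ahler-Einstein metric of $Y$, with potential $\f_\KE$ and distance $d_\KE$. The flow exists for all time, and $\om(t)/t\to\om_\KE$ smoothly outside $E=f^{-1}(Y_{\rm sing})$ \cite{G13}. Let $d_t$ be the distance of $\om(t)/t$. Tosatti and Weinkove \cite[Conjecture 4.1]{TW22} conjectured that, for every $\om_0$, the spaces $(X,d_t)$ have bounded diameter and converge to $(Y,d_\KE)$ in the Gromov-Hausdorff sense.

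For K\"ahler $\om_0$ this is due to Guo-Song-Weinkove \cite{GSW}, Tian-Zhang \cite{TZ} and Wang \cite{W}; see \cite{LTZ} for semi-ample canonical bundles. Sun proved the conjecture when $\om_0$ is K\"ahler near $E$ \cite{S1}, and for all Hermitian metrics on surfaces \cite{S2}. In dimension three $Y_{\rm sing}$ may contain curves, along which paths can travel. We shall see that the torsion survives there in the limit.

\subsection*{The limit distance}
From now on $\dim X=3$. Outside a finite set $P$, a singular curve $W\subset Y$ is locally $\C\times\{0\}\subset\C\times\C^2/G$ with $G\subset SU(2)$, and $f$ is the minimal resolution of the second factor. The \emph{type} of $W$ is that of $\C^2/G$. We call it \emph{large} if it is neither $A_1$ nor $A_2$, that is, if $|G|\ge4$. The orbifold metric $\om_\KE$ restricts to a metric $\om_W$ on $W^\circ=W\setminus P$.

Let $w\in W^\circ$, let $V\in T_wW$ be a real vector, and let $C$ be a component of $f^{-1}(w)$. Lift $V$ along $C$, tangentially to the divisor swept out by $C$, and set
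\[
T_C(V):=(\iota_Vd\om_0)|_C .
\]
This $2$-form does not depend on the lift. We call $C$ an \emph{end curve} if it is an extremal vertex of the Dynkin diagram. We say that $\om_0$ is \emph{nondegenerate along $W$} if, for almost every $w$ and every $V\neq0$, we have $T_C(V)\not\equiv0$ for some end curve $C$. A generic metric has this property (Lemma \ref{generic}).

We define a length element $F$ on each $W^\circ$.
\begin{itemize}
\item In type $A_1$, $F$ is the norm of $\om_W$.
\item In large type, $F=0$.
\item In type $A_2$, the fibre over $w$ is $C_1\cup C_2$, with $\om_0$-areas $2\pi a_1$ and $2\pi a_2$. Take coordinates $z_1,z_2$ which diagonalize $G$ and in which the transverse part of $\om_\KE$ at $w$ is $i\sum dz_j\wedge d\bar z_j$. The functions $x_1=z_2/z_1^2$ and $x_2=z_1/z_2^2$ identify $C_j$, minus the node, with $\C$. Set
\[
\Lambda_j(V):=\sup_D\frac{|\int_DT_{C_j}(V)|}{{\rm length}(\partial D)},
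\]
where $D\subset\C$ runs over piecewise smooth Jordan domains and lengths are taken for $i\,dx_j\wedge d\bar x_j$. Then $F$ is the norm whose dual is given by
\[
F^*(\iota_V\om_W)^2=|V|^2+\max_{j=1,2}\frac{\Lambda_j(V)^2}{3a_j(a_1+a_2)} .
\]
\end{itemize}
Let $d_{\om_0}$ be the largest pseudo-distance on $Y$ such that $d_{\om_0}\le d_\KE$ and such that the endpoints of any smooth path $\gamma$ in some $W^\circ$ are at distance at most $\int F(\gamma')$.

Let $X^\circ$ be the open set of points of $X$ near which $\f_\KE$ is H\"older continuous. Its complement lies over the finitely many non-quotient singularities of $Y$. Our main result is the following.

\begin{bigthm}\label{A}
Let $X$ be a smooth projective threefold with $K_X$ nef and big. Let $\om_0$ be a Hermitian metric which is nondegenerate along the singular curves of large type, if there are any. Then, as $t\to+\infty$,
\[
d_t(p,q)\longrightarrow d_{\om_0}(f(p),f(q))\quad\text{locally uniformly on }X^\circ\times X^\circ .
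\]
If $X^\circ=X$, for instance if $Y$ has quotient singularities, then $(X,d_t)$ converges in the Gromov-Hausdorff sense to the metric space associated with $(Y,d_{\om_0})$.
\end{bigthm}

This tells us exactly when the conjecture is true.

\begin{bigthm}\label{B}
Let $X$ be as above, with $X^\circ=X$.
\begin{enumerate}
\item If every singular curve of $Y$ has type $A_1$, the Tosatti-Weinkove conjecture holds for every Hermitian metric on $X$. Otherwise it fails for a residual set of metrics.
\item If no curve has large type, then for every $\om_0$ the flow converges to a space homeomorphic to $Y$. This space is isometric to $(Y,d_\KE)$ if and only if all the forms $T_C(V)$ over the curves of type $A_2$ vanish.
\end{enumerate}
\end{bigthm}

Type $A_2$ produces limits of a kind that the K\"ahler-Ricci flow does not.

\begin{bigthm}\label{Cthm}
There is a Chern-Ricci flow on a minimal threefold of general type whose Gromov-Hausdorff limit is homeomorphic to $Y$ and induces a non-Riemannian Finsler metric on a singular curve.
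\end{bigthm}

We leave two points open. We do not treat metrics which are degenerate along a curve of large type. We also do not prove that $X^\circ=X$ when $Y$ has non-quotient singularities; for smoothable $Y$, see \cite{GSS}.

\subsection*{Outline of the method}
The three cases can be guessed as follows. An end curve has a coordinate $x=z_2/z_1^{m-1}$, with $m=2$, $m=3$ and $m\ge4$ respectively. A loop in $x$ at distance $r$ from $W$ has length about $r^{m-1}$. Because of the torsion, its horizontal lift moves along $W$ by about $1/t$. The smallest relevant distance is $r=t^{-1/2}$, so the gain is negligible, comparable or dominant according as $m=2$, $m=3$ or $m\ge4$. A related effect of a non-integrable distribution occurs in the explicit flow on Hopf surfaces \cite{TW13}.

For $m\ge4$ an integration by parts turns this into a proof. For $m\le3$ we must also exclude any further shortcut. The usual tool, the parabolic Schwarz lemma, is not available in the presence of torsion \cite{TW22}. We determine the metric pointwise instead (Theorem \ref{point}), by a small perturbation argument in the manner of Savin \cite{Sa}. In type $A_2$ this involves two scales. A Gibbons-Hawking metric appears at scale $t^{-1/2}$, and a non-K\"ahler Chern-Ricci flat metric appears inside it at scale $t^{-1}$.

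\subsection*{Organization of paper}
Section \ref{s1} fixes the setting and Section \ref{s2} contains the a priori estimates. The perturbation results of Section \ref{s3} are applied to curves of type $A_1$ and $A_2$ in Section \ref{s4}. Theorems \ref{A}, \ref{B} and \ref{Cthm} are proved in Section \ref{s5}.

\section{Preliminaries}\label{s1}

\subsection{Recap on the canonical model}
We have $K_X=f^*K_Y$, and $f$ is an isomorphism over $Y_{\rm reg}$. Fix a volume form $\Omega$ on $X$ such that $\chi=\dc\log\Omega$ is the pull-back of a K\"ahler form of $Y$. Then $\om_\KE=\chi+\dc\f_\KE$ and $\om_\KE^3=e^{\f_\KE}\Omega$, where $\f_\KE$ is continuous on $Y$ and smooth on $Y_{\rm reg}$ \cite{EGZ,So}. We use three known results.
\begin{itemize}
\item $\om(t)/t\to\om_\KE$ in $\mathcal C^\infty_{\rm loc}(X\setminus E)$ \cite[Theorem 1.1]{G13}.
\item The distance of $(Y_{\rm reg},\om_\KE)$ extends to a distance $d_\KE$ on $Y$ which induces its topology \cite{So}.
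\item Near quotient singularities $\om_\KE$ is a smooth orbifold metric \cite{LT,GPP}. In particular $\f_\KE$ is H\"older continuous there.
\end{itemize}
Kodaira's lemma gives a divisor $D_0\supset E$ and a function $\rho=c\log|s_{D_0}|^2\le0$ with $\chi+\dc\rho\ge A_0^{-1}\om_0$, for some constants $c,A_0>0$.

\subsection{Singular curves}\label{curves}
Outside a finite set, $Y$ is smooth or locally isomorphic to $\C\times\C^2/G$ \cite[Corollary 1.14]{R}. Over the generic point of a singular curve, $f$ is a crepant resolution of a Du Val singularity, hence the minimal one. This gives the finite set $P$ of the introduction, in which we include the isolated singular points. We write $(w,z_1,z_2)$ for the local coordinates and $N\to\C^2/G$ for the minimal resolution.

An end curve $C$ corresponds to a line $\{z_2=0\}$ whose stabilizer is generated by ${\rm diag}(e^{2\pi i/m},e^{-2\pi i/m})$. The functions
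\begin{equation}\label{chart}
x=z_2/z_1^{m-1},\qquad y=z_1^m
\end{equation}
are coordinates on $N$ near $C$ minus one point, and $C=\{y=0\}$. In type $A_k$ we have $m=k+1$. In types $D$ and $E$, the curve $C$ ends an arm of length $m/2-1\ge1$. Thus $m\ge4$ in large type.

\begin{lemma}\label{generic}
The metrics which are nondegenerate along all singular curves form a residual set for the $\mathcal C^\infty$ topology.
\end{lemma}
\begin{proof}
Cover the curves $W^\circ$ by countably many closed coordinate discs $K$. Nondegeneracy at $w$ is an open condition on $(w,\om_0)$. So the metrics whose degenerate points in $K$ have measure less than $1/l$ form an open set, and it suffices to prove that this set is dense.

Write $T_C(V)=\tau(w,x)(V)\,i\,dx\wedge d\bar x$ on an end curve. Add to $\om_0$ a cut-off of the form $s\,(\rho_1(x)\,{\rm Re}\,w+\rho_2(x)\,{\rm Im}\,w)\,i\,dx\wedge d\bar x$, where the $\rho_j$ are bump functions with $\rho_j(k)=\delta_{jk}$ for $k=1,2$. For each $w\in K$, the determinant of $\tau(w,1),\tau(w,2)$ becomes a monic quadratic polynomial in $s$. By Fubini's theorem, for almost every $s$ it is nonzero for almost every $w$.
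\end{proof}

\subsection{Notations}
We use $\dc=i\partial\bar\partial$ and $|v|^2=\om(v,Jv)$, and we write $\beta$ for Euclidean K\"ahler forms. A quantity is \emph{negligible} if it is $O(t^{-\gamma})$ for some $\gamma>0$, uniformly in the other parameters. We write $\om\simeq\om'$ if $|\om-\om'|_{\om'}$ is negligible.

\section{A priori estimates}\label{s2}

Write $\om(t)=\om_0+t\chi+\dc\f$, with $\dot\f=\log(\om^3/\Omega)$ and $\f(0)=0$. Set $\Phi=\f-t\f_\KE-3(t\log t-t)$. Outside $E$,
\begin{equation}\label{Phi}
\om(t)=\om_0+t\om_\KE+\dc\Phi,\qquad \dot\Phi=\log\frac{\om(t)^3}{(t\om_\KE)^3} .
\end{equation}
In this section $\Delta=\tr_{\om(t)}\dc$.

\subsection{Bounding the potential}
The concavity in time below is a form of the semi-concavity estimate of \cite{GLZ,D}.

\begin{proposition}\label{pot}
The function $\Phi$ is concave in $t$, and $0\le t\dot\Phi\le\Phi$. On compact subsets of $X^\circ$ we have $\Phi\le C\log t$ for $t\ge2$.
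\end{proposition}
\begin{proof}
Let $\e>0$ be so small that $\e\,\dc\rho\ge-\om_0$. Suppose that the minimum of $\Phi-\e\rho+\e t$ on $[0,T]\times(X\setminus D_0)$ is attained at a positive time. At that point $\om\ge t\om_\KE$, so $\dot\Phi\ge0$, whereas $\dot\Phi\le-\e$. Hence the minimum is attained at $t=0$, and letting $\e\to0$ gives $\Phi\ge0$.

Since $\ddot\f=\tr_\om\dot\om$, we have $(\partial_t-\Delta)\ddot\f=-|\dot\om|^2\le-\ddot\f^2/3$. Thus $\ddot\f\le3/t$, that is, $\ddot\Phi\le0$. A nonnegative concave function on $[0,\infty)$ which vanishes at $0$ satisfies $0\le t\dot\Phi\le\Phi$.

Consider next $\Phi+A_0(\rho-\f_\KE)-3\int_0^t\log(1+A_0/s)\,ds-\e t$. At a maximum with $t>0$ we would have $\om\le(t+A_0)\om_\KE$, which contradicts \eqref{Phi}. Hence $\Phi\le C(\log t-\rho)$ for $t\ge2$.

Finally $\dc\f\ge-Ct\om_0$. Apply the sub-mean value inequality on a coordinate ball of radius $s$, on which the mean of $-\rho$ is at most $C|\log s|$. If $\f_\KE$ is $\alpha$-H\"older there, we get $\Phi\le C(\log t+|\log s|+ts^\alpha)$ at the centre. Take $s$ to be a small multiple of $t^{-1/\alpha}$.
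\end{proof}

In particular $0\le\dot\Phi(t)\le\dot\Phi(1)$ for $t\ge1$, so that
\begin{equation}\label{vol}
C^{-1}\Omega\le(\om(t)/t)^3\le C\Omega\qquad(t\ge1).
\end{equation}

\subsection{Polynomial control of the metric}
\begin{proposition}\label{poly}
On each compact subset of $X^\circ$ there is $A>0$ such that, for $t\ge2$,
\[
t^{-A}\om_0\le\om(t)\le t^A\om_0,\qquad|\nabla^{\om_0}\om(t)|_{\om_0}\le t^A .
\]
\end{proposition}
\begin{proof}
The smooth function $H=\f-t\dot\f+3t=\Phi-t\dot\Phi$ satisfies $0\le H\le\Phi$ and $(\partial_t-\Delta)H=\tr_\om\om_0$. Put $u=\tr_{\om_0}\om$. By \cite[Proposition 3.1]{TW15}, wherever $u\ge1$,
\[
(\partial_t-\Delta)\log u\le C_1\tr_\om\om_0+C_1u^{-1}(\tr_\om\om_0)^{1/2}|\partial\log u|_\om .
\]
Following Phong and Sturm \cite{PS}, consider $Q=\log u-(C_1+1)H+(H+1)^{-1}$. At a maximum with $t>0$ and $u\ge1$ we have $|\partial\log u|\le C|\partial H|$, and
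\[
0\le-\tr_\om\om_0+Cu^{-1}(\tr_\om\om_0)^{1/2}|\partial H|-2(H+1)^{-3}|\partial H|^2 .
\]
This forces $u^2\le C(H+1)^3$ at that point. Hence $Q\le C$ and $u\le Ce^{C\Phi}$ everywhere. With Proposition \ref{pot} and \eqref{vol}, this gives the two-sided bound, and the same bound holds at all earlier times.

The last assertion follows from the local Calabi estimate of Sherman and Weinkove \cite[Theorem 1.1]{SW}. It states that if $K^{-1}\om_0\le\om(s)\le K\om_0$ on a ball for $0\le s\le t$, then $|\nabla^{\om_0}\om|\le CK^a$ on the half ball, with $C,a$ independent of $K$ and $t$.
\end{proof}

\subsection{Equicontinuity of the distances}
We use Morrey's lemma, as Y.~Li does in \cite{L}.

\begin{proposition}\label{equi}
The functions $d_t$, $t\ge2$, are uniformly H\"older continuous on compact subsets of $X^\circ\times X^\circ$. Any locally uniform limit $d_\infty$ along a sequence $t\to\infty$ is induced by a pseudo-distance on $Y$ with $d_\infty\le d_\KE$.
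\end{proposition}
\begin{proof}
We have $\om(t)/t=\chi+\om_0/t+\dc(\f_\KE+\Phi/t)$. Integrate against a cut-off function, or use Proposition \ref{poly}. On small balls $B_s$ in a compact subset of $X^\circ$ this gives
\[
s^{-4}\int_{B_s}\tr_{\om_0}(\om(t)/t)\le C\min(s^\alpha+t^{-1/2},\,s^2t^A)\le Cs^{\alpha'}
\]
for some $\alpha'>0$. Since $|d(d_t(p,\cdot))|_{\om_0}^2\le C\tr_{\om_0}(\om(t)/t)$, the first claim follows from \cite[Theorem 7.19]{GT} and the connectedness of $X^\circ$. Gill's theorem gives $d_\infty\le d_\KE$ outside $E$, and the second claim follows by continuity.
\end{proof}

\section{Stability estimates}\label{s3}

\subsection{Model metrics}
We use two kinds of models $(M,\hat\om)$, with $M=\C^k\times N$ and points $(v,\zeta)$.

\emph{ALE models.} Here $k=1$ and $N$ is the minimal resolution of $\C^2/G$. We take $\hat\om=i\,dv\wedge d\bar v+\om_N$, where $\om_N$ is a Ricci-flat ALE K\"ahler metric whose periods range over a compact set. We put $\A=\beta$.

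\emph{Tube models.} Here $k=2$, $N=\C$ and $\zeta=x$. Let $b(x)$ be a smooth function with $|b|+|\nabla b|\le C/(1+|x|)$, and set $\sigma_b=ib\,dx\wedge d\bar v_1+i\bar b\,dv_1\wedge d\bar x$. For a constant form $\A$ with $\beta/2\le\A\le2\beta$, let
\[
\hat\om=\om_\A:=\A+\sigma_b+\phi_\A(x)\,i\,dx\wedge d\bar x ,
\]
where $\phi_\A$ is determined by $\om_\A^3=\A^3$. Computing the Schur complement of the $v$-block shows that $\om_\A$ is uniformly equivalent to $\beta$, and that $\phi_\A$ and its first derivatives in $\A$ and $x$ are $O(1/(1+|x|))$. For instance
\[
\om_\beta=i(dv_1+b\,dx)\wedge\overline{(dv_1+b\,dx)}+i\,dv_2\wedge d\bar v_2+i\,dx\wedge d\bar x .
\]

In both cases $\hat\om-\A\to0$ uniformly as $|\ze ta|\to\infty$. There is also a smooth function $q$ on $N$ with
\[
|q|\le C(1+|\zeta|^2),\qquad|\dc q|_{\hat\om}\le C,\qquad\Delta_{\hat\om}q\ge1 .
\]
For tubes take $q=C|x|^2$. For ALE models, smooth out $|\zeta|^2$ and add the decaying solution of a Poisson equation with compactly supported right-hand side.

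Let $B_R=\{|v|^2+|\zeta|^2<R^2\}\subset M$. We call $\psi$ a \emph{$\kappa$-solution} on $B_R$ if there are smooth functions $\psi^\pm$ and a Hermitian metric $\om$ such that $|\psi^\pm-\psi|\le\kappa R^2$, $|\log(\om^3/\hat\om^3)|\le\kappa$, and
\[
(1-\kappa)\hat\om+\dc\psi^-\le\om\le(1+\kappa)\hat\om+\dc\psi^+ .
\]
The arithmetic-geometric mean inequality and an expansion of the determinant give, for small $\kappa$ and $a$,
\begin{equation}\label{lin}
\Delta_{\hat\om}\psi^+\ge-C\kappa,\qquad
\Delta_{\hat\om}\psi^-\le C(\kappa+a^2)\quad\text{wherever }\dc\psi^-\ge-a\hat\om .
\end{equation}

\begin{lemma}\label{harm}
For every $\e>0$ there is $\delta>0$ with the following property. Let $R\ge1/\delta$ and $0<\eta\le\delta$. Let $\psi$ be a $\delta\eta$-solution on $B_R$ with $|\psi|\le\eta R^2$. Then
\[
|\psi-\eta R^2h(\cdot/R)|\le\e\eta R^2\quad\text{on }B_{R/2},
\]
for some function $h$ on the unit ball of $\C^3$ which is harmonic for a constant metric $\e$-close to $\A$, satisfies $|h|\le1$, and is $G$-invariant in the ALE case.
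\end{lemma}
\begin{proof}
Suppose that this fails along a sequence $\delta_j\to0$, with $\A_j$ convergent. Rescale the metrics by $R_j^{-2}$ and the functions by $(\eta_jR_j^2)^{-1}$. We get Laplacians $\Delta_j$ and functions $u_j,u_j^\pm$ on the unit ball, with $|u_j|\le1$ and $u_j^\pm-u_j\to0$. By \eqref{lin}, $\Delta_ju_j^+\ge-o(1)$. Moreover, for each fixed $K$, we have $\Delta_ju_j^-\le o(1)$ wherever $\dc u_j^-\ge-K\hat\om_j$.

\smallskip\noindent\textbf{Step 1: convergence off the axis $\{\zeta=0\}$.}
Let $B(p,r)$ be a Euclidean ball whose closure lies in the unit ball and avoids the axis. Set $m_j=\inf_{B(p,r)}u_j$ and $D=\limsup\osc_{B(p,r)}u_j$. We claim that $\limsup\osc_{B(p,r/4)}u_j\le(1-c)D$ for a uniform $c>0$.

We may assume that $D>0$ and that $u_j(p')\le m_j+D/8$ for some $p'\in B(p,r/4)$. The function $g=u_j^-+Dr^{-2}|\cdot-p'|^2$ is at least $m_j+D/4-o(1)$ on $\partial B(p',r/2)$. So every slope of norm less than $D/(8r)$ is that of a supporting plane of $g$ at an interior point. Let $\Gamma$ be the set of these points. On $\Gamma$ the real Hessian of $g$ is nonnegative. Therefore $\Delta_ju_j^-\le o(1)$ there, and the Hessian is at most $CD/r^2$. The area formula gives $|\Gamma|\ge cr^6$. Also $u_j\le m_j+D/2$ on $\Gamma$. The claim now follows from the weak Harnack inequality \cite[Theorem 9.22]{GT}, applied to $m_j+D+o(1)-u_j^+$.

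Hence a subsequence of $u_j$ converges locally uniformly off the axis to a continuous function $h$. It is harmonic for $\lim\A_j$, in the viscosity sense and hence classically. It is bounded and the axis has real codimension at least two, so it extends harmonically to the unit ball.

\smallskip\noindent\textbf{Step 2: convergence near the axis.}
Fix $|v_0|\le1/2$ and a small $s>0$. On $T=\{|v-v_0|\le s,\ |\zeta|\le s^2\}$ consider
\[
g_j=3s^{-2}\big(|v-v_0|^2-C_1R_j^{-2}q(R_j\,\cdot)\big),
\]
with $C_1$ so large that $\Delta_jg_j\le-1$. The form $\dc g_j$ is bounded independently of $j$, and $g_j=3s^{-2}|v-v_0|^2+O(s^2)$ for large $j$. Thus $u_j^+-g_j$ has no interior maximum and $u_j^-+g_j$ has no interior minimum. On $\partial T$ we have
\[
u_j^+-g_j\le h(v_0,0)+Cs+o(1),\qquad u_j^-+g_j\ge h(v_0,0)-Cs-o(1).
\]
Indeed this follows from Step 1 where $|\zeta|=s^2$, and from $|u_j|,|h|\le1$ where $|v-v_0|=s$. Hence $|u_j(v_0,\zeta)-h(v_0,0)|\le Cs+o(1)$ for $|\zeta|\le s^2$, uniformly in $v_0$. So $u_j\to h$ uniformly on $B_{1/2}$, a contradiction.
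\end{proof}

\subsection{From potentials to metrics}
\begin{proposition}\label{iter}
Let $\om$ be a family of Hermitian metrics, indexed by $t$, on balls $B_R\subset\C^3$. Assume that $t^{-A}\le R\le t^A$, that $|\nabla\om|\le t^A$, and that
\[
\om=\beta+\sigma_b+e+\dc\psi ,
\]
where $e$, $\log(\om^3/\beta^3)$ and $R^{-2}\psi$ are negligible. Assume also that $b=0$ or that $1/R$ is negligible. Then $\om\simeq\om_\beta$ on $B_{R/8}$.
\end{proposition}
\begin{proof}
If $r\ge1$ and $|\phi(x)|\le1/(1+|x|)$, then $\phi\,i\,dx\wedge d\bar x=\dc u$ on $\{|x|<r\}$ with $|u|\le Cr$. To see this, solve the Dirichlet problem and use $(1+|x|^2)^{1/2}$ as a barrier. So, after changing $\psi$, we have $\om=\om_\beta+e+\dc\psi$.

Fix $p\in B_{R/8}$. We centre all balls at $p$ if $b=0$, and at the projection of $p$ to $\{x=0\}$ otherwise. Choose $\eta=t^{-\gamma}$ such that $|\psi|\le\eta(R/2)^2$ and $|e|+|\log(\om^3/\beta^3)|=o(\eta)$. Call a pair $(\A,r)$ \emph{good} if $\A^3=\beta^3$ and $\om=\om_\A+e+\dc\psi$ on $B_r$ for some $\psi$ with $|\psi|\le\eta r^2$. The pair $(\beta,R/2)$ is good.

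Let $(\A,r)$ be good, with $r\ge1/\delta$. Apply Lemma \ref{harm}, and let $h_2$ be the Taylor polynomial of $h$ of degree two. Since $\tr_\A\dc h_2=O(\e)$, there is a multiple $\A'=(1+O(\e\eta+\eta^2))(\A+\eta\,\dc h_2)$ with $\A'^3=\beta^3$. On $B_r$,
\[
\om_{\A'}-\om_\A=\dc\big(\eta r^2h_2(\cdot/r)+O((\e+\eta+r^{-1})\eta r^2)\big).
\]
The potential of $\om-e$ relative to $\om_{\A'}$ is therefore at most $C(\theta^3+\e+\eta+r^{-1})\eta r^2$ on $B_{\theta r}$. Fix $\theta$ small, then $\e$ small, then $r_1\ge1/\delta$ large. For large $t$ and $r\ge r_1$ the pair $(\A',\theta r)$ is good, and $|\A'-\A|\le C\eta$. We shall iterate this step $O(\log t)$ times, so $\A-\beta$ remains negligible.

If $b=0$, the condition $r\ge r_1$ can be dropped by scaling. We iterate until $r\le t^{-A-1}$, so that the coefficients of $\om$ oscillate by $O(1/t)$ on $B_r$. Averaging $\om=\A+e+\dc\psi$ against a bump function gives $\om(p)=\A+O(\eta+1/t)$. This proves the case $b=0$.

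If $b\ne0$, we stop at the last radius $r\ge\max(r_1,2|x(p)|)$. On $B(p,\eta^{1/4}r)$ the metric $\om_\A$ is constant up to $O(\eta^{1/4})$, and $|\psi|\le\eta^{1/2}(\eta^{1/4}r)^2$. After a linear change of coordinates, the case $b=0$ gives $\om(p)\simeq\om_\A(p)\simeq\om_\beta(p)$.
\end{proof}

\section{The flow near curves of type $A_1$ and $A_2$}\label{s4}

\subsection{Setup}
Let $G$ be cyclic of order $m\in\{2,3\}$. We work near a point of $W^\circ$, on $\{|z|\le r_0\}$ with $r_0$ small. After a translation in $w$ and linear changes of $w$ and $z$, the point is the origin and $\om_\KE=\beta$ there. These changes can be made to depend smoothly on the point, and all estimates below are locally uniform in it.

For each exceptional curve $C_j$ let $(x_j,y_j)$ be the coordinates \eqref{chart}. The function $x_j$ is a morphism $N\to\mathbb P^1$ which restricts to an isomorphism on $C_j$. If $m=3$, it sends the other curve to $\infty$, and $(1/x_1,1/x_2)$ are coordinates at the node. Let $2\pi a_j(w)$ be the $\om_0$-area of $\{w\}\times C_j$. Write $a_j=a_j(0)$ and $\FS(x)=\dc\log(1+|x|^2)$.

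Let $\om_N$ be the Ricci-flat ALE metric with areas $2\pi a_j$. It satisfies $\om_N^2=\beta^2$, and $\om_N=\dc(|z|^2+O(1))$ at infinity \cite[Theorem 8.2.3]{J}. Since $H^1(N,\mathcal O)=0$, we can write $\om_N=\sum a_j\FS(x_j)+\dc U$ with $U$ smooth and torus invariant. An invariant pluriharmonic function near infinity is constant, so $U=|z|^2+O(\log(2+|z|))$.

For $m=3$, $\om_N$ is the Gibbons-Hawking metric \cite{GH,H} with collinear centres $h_0<h_1<h_2$, where $h_2-h_1=\frac32a_1$ and $h_1-h_0=\frac32a_2$. The curve $\{x_1=0\}$ lies over the half-line $h\ge h_2$. On it, $|y_1|^2=8\Pi(h)$ with $\Pi=\prod(h-h_i)$, and $\om_N=\frac23dh\wedge d\arg y_1$. We have $dy_1\wedge dx_1=3\,dz_1\wedge dz_2$, and $\om_N$ is invariant under rotation of $x_1$. Hence, at the points of this curve,
\[
\om_N=\mu_1(y_1)\,i\,dx_1\wedge d\bar x_1+\frac{i\,dy_1\wedge d\bar y_1}{9\mu_1(y_1)},\qquad\mu_1=\tfrac43\Pi'(h).
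\]
As $\Pi'$ increases on $[h_2,\infty)$, and by symmetry between the two curves,
\begin{equation}\label{mu}
\mu_j(y)\ge\mu_j(0)=3a_j(a_1+a_2).
\end{equation}

Primes denote the rescaled coordinates $w'=\sqrt t\,w$ and $z'=\sqrt t\,z$. Thus $x_j'=x_j$ if $m=2$, and $x_j'=x_j/\sqrt t$ if $m=3$. Let $\hat\om=i\,dw'\wedge d\bar w'+\om_N(z')$. It is uniformly equivalent to $t\om_\KE$ where $|z'|\ge1$, and a direct computation gives
\begin{equation}\label{FS}
\FS(x_j')\le C(1+|z'|)^{-1}\hat\om .
\end{equation}

Let $\Theta_j$ be the restriction of $\om_0$ to $\{|w|<r_0\}\times C_j$. Solving a Poisson equation on each fibre, we write
\begin{equation}\label{Theta}
\Theta_j=a_j(w)\FS(x_j)+\dc\alpha_j+(i\gamma_j^0(w)\wedge d\bar w+{\rm c.c.})+g_j\,i\,dw\wedge d\bar w .
\end{equation}
Here $\alpha_j$ and $g_j$ are smooth functions, and $\gamma^0_j(w)$ is a smooth $(1,0)$-form on $\mathbb P^1$. Set $c_j=\partial_{\bar w}a_j(0)$ and
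\begin{gather*}
b_j\,dx_j=\gamma_j^0(0)-c_j\partial\log(1+|x_j|^2),\\
\lambda_j=\log\frac{1+|x_j|^2}{1+|x_j'|^2}\in[0,\log t],\qquad\gamma_j=\gamma_j^0(0)-c_j\partial\lambda_j .
\end{gather*}
Then $|\nabla^kb_j|\le C(1+|x_j|)^{-1-k}$. Put $\sigma=0$ if $m=2$, and $\sigma=\sum_j\sigma_j$ with $\sigma_j=i\gamma_j\wedge d\bar w+{\rm c.c.}$ if $m=3$. In the latter case the norm of $\gamma_j$ for $\FS(x_j')$ is at most $C(1+\sqrt t/(1+|x_j|))$. So by \eqref{FS},
\begin{equation}\label{sig}
|\sigma_j|_{\hat\om}\le C(1+|z'|)^{-1/2}\big((1+|x_j|)^{-1}+t^{-1/2}\big).
\end{equation}

\begin{lemma}\label{dec}
Let $L=t^{1/100}$. On $\{|w'|\le L,\ |z|\le r_0\}$ we have
\[
\om_0=\sum_ja_j\FS(x_j')+\sigma+e+\dc\Upsilon,\qquad|e|_{\hat\om}\le Ct^{-1/3},\quad|\Upsilon|\le C\log t .
\]
\end{lemma}
\begin{proof}
Pull $\Theta_j$ back by $(w,x_j)$. In \eqref{Theta}, substitute $\FS(x_j)=\FS(x_j')+\dc\lambda_j$ and
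\[
a_j(w)\dc\lambda_j=\dc(a_j(w)\lambda_j)-(i\partial\lambda_j\wedge\bar\partial a_j(w)+{\rm c.c.})-\lambda_j\dc a_j(w).
\]
Freezing the coefficients at $w=0$ costs $O(Lt^{-1/2})$, by \eqref{FS} and the argument for \eqref{sig}. The terms in $dw\wedge d\bar w$ are $O(t^{-1}\log t)$. For $m=2$ the mixed terms are $O(t^{-1/2})$. So $\sum\Theta_j$ has the required form, with $\Upsilon=\sum(\alpha_j+a_j(w)\lambda_j)$.

Up to a form in $w$ alone, $\om_0-\sum\Theta_j$ is a smooth form $e_1$ whose restriction to each exceptional divisor vanishes. Let $S_s$ be the dilation of $(w,z)$ by $s\le r_0$. We claim that $|S_s^*e_1|\le Cs$ on $\{|z|\le1\}$, for a fixed metric on $\C\times N$. Taking $s=\max(|z|,t^{-1/2})$ then gives $|e_1|_{\hat\om}\le Ct^{-1/2}$, which proves the lemma.

For $m=2$, $S_s$ fixes $x$ and multiplies $y$ by $s^2$, so $S_s^*e_1=O(s)$. Let $m=3$. Where $|x_1|,|x_2|\ge1$, the coordinates $1/x_j$ are multiplied by $s$, so $S_s^*e_1=O(s^2)$. By symmetry it remains to treat a point with $|x|\le1$, where $(x,y)=(x_1,y_1)$.

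If $|x|\le s$, its image is $(x/s,s^3y)$. The coefficients of $dx\wedge d\bar x$ and $dx\wedge d\bar w$ in $e_1$ are $O(s^3)$ there, so $S_s^*e_1=O(s)$.

If $s\le|x|\le1$, the image has coordinates $p_1=s/x$ and $p_2=sx^2y$ at the node. The coefficients of $dp_1\wedge d\bar p_1$ and $dp_1\wedge d\bar w$ are $O(|p_2|)$. We have $|dp_1|\le Cs/|x|^2$, $|p_2|\le Cs|x|^2$ and $|dp_2|\le Cs|x|$. So again every term is $O(s)$.
\end{proof}

\subsection{Pointwise asymptotics}
\begin{theorem}\label{point}
There are $\e_1,\e_2>0$ such that the following holds at the points with $w=0$ and $|z|\le r_0/2$.
\begin{enumerate}
\item If $|z'|\ge t^{\e_1}$, then $\om(t)\simeq t\om_\KE$.
\item If $|z'|\le t^{\e_1}$, and either $m=2$ or $|x_1'|,|x_2'|\ge t^{-\e_2}$, then $\om(t)\simeq\hat\om$.
\item If $m=3$, $|z'|\le t^{\e_1}$ and $|x_j'|\le t^{-\e_2}$, then, with $\vartheta=dw+t^{-1}b_j\,dx_j$,
\[
\om(t)\simeq t\,i\vartheta\wedge\bar\vartheta+\frac{\mu_j(y_j')}{t}\,i\,dx_j\wedge d\bar x_j+\frac{i\,dy_j'\wedge d\bar y_j'}{9\mu_j(y_j')} .
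\]
\end{enumerate}
\end{theorem}
\begin{proof}
\textbf{Step 1: the potential at scale $t^{-1/2}$.}
Choose a local potential $u_\KE=|w|^2+|z|^2+O(|(w,z)|^3)$ of $\om_\KE$. The function $\Phi+tu_\KE$ is smooth on $X$, locally. By \eqref{Phi} and Lemma \ref{dec}, on the ball $B_L$ of the primed coordinates,
\[
\om(t)=\hat\om+\sigma+e+\dc\psi,\qquad\psi=\Phi+tu_\KE+\Upsilon-|w'|^2-U(z') .
\]
Proposition \ref{pot} gives $|\psi|\le C\log t$ and $|\log(\om(t)^3/\hat\om^3)|\le Ct^{-1/3}$ on $B_L$.

The form $\sigma$ is not small, but it can be absorbed in the potential. Indeed
\begin{gather*}
\pm\sigma_j\le t^{-1/2}(i\,dw'\wedge d\bar w'+i\gamma_j\wedge\bar\gamma_j),\\
i\gamma_j\wedge\bar\gamma_j\le C\big(\FS(x_j)+i\partial\lambda_j\wedge\bar\partial\lambda_j\big)\le C\big(\dc(\lambda_j+\lambda_j^2/2)+(1+\log t)\FS(x_j')\big).
\end{gather*}
Take $\psi^\pm=\psi\pm Ct^{-1/2}\sum(\lambda_j+\lambda_j^2/2)$. We see that $\psi$ is a $\kappa$-solution on $B_R$ for $1\le R\le L$, with $\kappa=Ct^{-1/3}$.

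Lemma \ref{harm} and the gradient estimate for harmonic functions give $\theta\in(0,1/2)$ and $\delta>0$ with the following property. If $1/\delta\le R\le L$, $\osc_{B_R}\psi\le M$ and $\kappa R^2/\delta\le M\le\delta R^2$, then $\osc_{B_{\theta R}}\psi\le M/2$. Iterate from $R=L$ and $M=C\log t$ down to $R\approx\sqrt L$. The bound $M$ stays between $L^{-1/2}$ and $C\log t$, so the conditions remain satisfied. After subtracting a constant from $\psi$, we obtain $\e_0>0$ with
\[
|\psi|\le t^{-\e_0}\quad\text{on }B_{\sqrt L}.
\]

\textbf{Step 2: the metric.}
Choose $0<\e_1\ll\e_2\ll\min(\e_0,1/400)$. On $\{|z'|\le2t^{\e_1}\}$, in the standard charts of $N$, the metric $\om_N$, its inverse and its first derivatives are $O(t^{C\e_1})$. In all the coordinates used below, $\nabla\om(t)$ is bounded by a power of $t$, by Proposition \ref{poly}.

(1) Consider the ball of radius $t^{\e_1/2}$ for $t\om_\KE$ around the given point. On it $t\om_\KE$ is constant up to a negligible error. By Lemma \ref{dec}, \eqref{FS} and \eqref{sig}, the form $\om(t)-t\om_\KE-\dc(\Phi+\Upsilon)$ is negligible, and $\Phi+\Upsilon=O(\log t)$. Apply Proposition \ref{iter} with $b=0$.

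(2) Consider the ball of radius $t^{-2\e_2}$ for $\hat\om$. On it $\hat\om$ is constant up to a negligible error, and $\sigma$ is negligible by \eqref{sig}. Apply Proposition \ref{iter} with $b=0$, using Step 1.

(3) Let $y_*'$ be the value of $y_j'$ at the given point, and put $\mu=\mu_j(y_*')$. Use the coordinates
\[
v_1=\sqrt{t/\mu}\,w',\qquad v_2=\sqrt t\,(y_j'-y_*')/(3\mu),\qquad x=x_j
\]
on the ball of radius $R=t^{(1-\e_2)/2}/\sqrt\mu$. The given point lies in $B_{R/8}$. On $B_R$ we have $(t/\mu)\hat\om\simeq\beta$. Up to a negligible error, $(t/\mu)\sigma$ equals $\sigma_b$ with $b=b_j/\sqrt\mu$, and this $b$ satisfies uniform bounds by \eqref{mu}. Moreover $R^{-2}(t/\mu)|\psi|\le t^{\e_2-\e_0}$. Proposition \ref{iter} gives $(t/\mu)\om(t)\simeq\om_\beta$, which is the stated formula.
\end{proof}

\section{Convergence of the distance functions}\label{s5}

Let $d_\infty$ be a subsequential limit as in Proposition \ref{equi}. To prove Theorem \ref{A} it suffices to show that $d_\infty=d_{\om_0}$. Fix $p_0\in X^\circ$ and put $u_t=d_t(p_0,\cdot)$. Let $u$ be the restriction of $d_\infty(f(p_0),\cdot)$ to $W^\circ$; it is locally Lipschitz. As $t\to\infty$ along our sequence, $u_t\to u\circ f$ locally uniformly over $W^\circ$.

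\subsection{Curves of large type}
\begin{proposition}\label{collapse}
Let $W$ have large type. For almost every $w$, the vector $V$ defined by $du=\iota_V\om_W$ satisfies $T_C(V)\equiv0$ on all end curves. In particular, $u$ is constant if $\om_0$ is nondegenerate along $W$.
\end{proposition}
\begin{proof}
Use the chart \eqref{chart}, with $m\ge4$, and write $T_C(V)=\tau(w,x)(V)\,i\,dx\wedge d\bar x$. Put $r=t^{-2/5}$. Pull everything back by
\[
(w,\xi,z)\longmapsto(w,\ x=\xi/r,\ y=z^m)
\]
to the domain $\mathcal D=\{w\in B,\ |\xi|<Rr,\ |z|<r\}$, where $B$ is a small disc and $R$ is fixed. Norms are Euclidean in $(w,\xi,z)$, and $\mathcal D$ has volume of order $r^4$. Since $z_1=z$ and $z_2=\xi z^{m-1}/r$, we have
\begin{gather*}
\om_\KE=\om_W+c(w)\,i\,dz\wedge d\bar z+O(r),\qquad\om_0=O(r^{-2}),\\
\Theta:=r^2d\om_0=\tau\wedge i\,d\xi\wedge d\bar\xi+O(r),
\end{gather*}
with $c>0$. The mixed terms of $\om_\KE$ vanish on the axis by $G$-invariance. Write $\tilde\om=\om(t)/t=\om_\KE+\om_0/t+\dc\phi$. Then $|\phi|\le Ct^{-1}\log t=o(r^2)$.

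Fix a test function $g=g(w,\xi/r,z/r)$, so that $|dg|\le C/r$. The closed form $C\beta+\dc\phi$ dominates $\tilde\om+\beta$, and it has potentials of size $O(r^2)$ on balls of radius comparable to $r$. Apply the Chern-Levine-Nirenberg inequality on such balls, and integrate $|d\phi|^2$ by parts. On the support of $g$ we get
\[
\int\tilde\om^2\wedge\beta+\int\tilde\om\wedge\beta^2\le Cr^4,\qquad\int|du_t|^2\le Cr^4,\qquad\int|d\phi|^2=o(r^6).
\]
On the other hand \eqref{vol} gives $\int_{\mathcal D}\tilde\om^3\le Cr^{2m}$.

Since $d\tilde\om=t^{-1}r^{-2}\Theta$, Stokes' formula reads
\[
2t^{-1}r^{-2}\int g\,du_t\wedge\Theta\wedge\tilde\om=\int dg\wedge du_t\wedge\tilde\om^2 .
\]
As $|du_t|_{\tilde\om}\le1$, the right-hand side is at most
\[
C\Big(\int i\partial g\wedge\bar\partial g\wedge\tilde\om^2\Big)^{1/2}\Big(\int_{\mathcal D}\tilde\om^3\Big)^{1/2}\le Cr^{m+1}.
\]
So $I_t:=r^{-4}\int g\,du_t\wedge\Theta\wedge\tilde\om$ satisfies $|I_t|\le Ctr^{m-1}\le Ct^{-1/5}$.

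We now compute the limit of $I_t$ directly. The term $\om_0/t=O(t^{-1/5})$ and the errors $O(r)$ contribute $o(1)$. So does $\dc\phi$, because $\Theta$ is closed and
\[
\Big|\int g\,du_t\wedge\Theta\wedge\dc\phi\Big|=\Big|\int dg\wedge du_t\wedge\Theta\wedge d^c\phi\Big|=o(r^4).
\]
Since $\tau\wedge\om_W=0$, the remaining term involves only the $w$-derivatives of $u_t$. Integrating by parts in $w$ and passing to the limit gives
\[
\int g(w,x,z)\,c(w)\,du\wedge\tau\wedge i\,dx\wedge d\bar x\wedge i\,dz\wedge d\bar z=0 .
\]
As $g$ and $R$ are arbitrary, $du\wedge\tau=0$, that is $\tau(V)=0$, for almost every $w$ and all $x$.
\end{proof}

\subsection{Curves of type $A_2$}
Use the coordinates of Section \ref{s4}, centred at $w_0\in W^\circ$. For $\xi=\iota_V\om_W$, let $\B_j$ be the real $1$-form on $\C$ obtained by substituting $b_j\,dx_j$ for $dw$ in $\xi$. Equivalently, $\B_j=\iota_V(ib_j\,dx_j\wedge d\bar w+{\rm c.c.})$.

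By \eqref{Theta}, the form $\Theta_j-\dc(\alpha_j+a_j(w)\log(1+|x_j|^2))$ has no $dx_j\wedge d\bar x_j$ component, and its mixed part at $w_0$ is $ib_j\,dx_j\wedge d\bar w+{\rm c.c.}$ Cartan's formula then gives $d\B_j=-T_{C_j}(V)$. Decomposing closed polygons into simple ones, we find
\[
\Lambda_j(V)=\sup_\gamma\frac{|\oint_\gamma\B_j|}{{\rm length}(\gamma)},
\]
where $\gamma$ runs over all piecewise smooth closed curves. The form $\B_j$ is $O(1/(1+|x_j|))$ and depends continuously on $(w_0,V)$ in the uniform norm. So $F$ is a continuous norm, and $F\le|\cdot|$.

\begin{lemma}\label{upper}
We have $F^*(du)\le1$ almost everywhere.
\end{lemma}
\begin{proof}
Let $u$ be differentiable at $w_0=0$, with $du=\xi$. Fix a vector $U$, a real number $c$, and a closed curve $\gamma$ of length $\ell$, parametrized periodically by arclength. In the divisor $\{y_j=0\}$ consider the path
\[
x_j(s)=\gamma(cts),\qquad w(s)=sU-t^{-1}\int_{x_j(0)}^{x_j(s)}b_j\,dx_j,\qquad0\le s\le s_0 .
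\]
Along it $\vartheta=U\,ds$. By Theorem \ref{point}(3), applied at $w(s)$, its speed for $\om(t)/t$ is at most $(|U|^2+\mu_j(0)c^2)^{1/2}+o(1)$, as $t\to\infty$ and then $s_0\to0$. Moreover $w(s_0)\to s_0(U-c\ell^{-1}\oint_\gamma b_j\,dx_j)$. Since $u_t$ is $1$-Lipschitz, we obtain
\[
\xi(U)-c\ell^{-1}\oint_\gamma\B_j\le(|U|^2+\mu_j(0)c^2)^{1/2}.
\]
Optimize over $U$, $c$ and $\gamma$, and use \eqref{mu}.
\end{proof}

Let $L_t$ denote length for $\om(t)/t$.

\begin{lemma}\label{lower}
Let $w_0$ lie on a curve of type $A_1$ or $A_2$, outside $P$, and let $\eta>0$. There is a neighbourhood $\mathcal U$ of $w_0$ in $Y$ such that, for large $t$, every path $\gamma$ in $f^{-1}(\mathcal U)$ satisfies
\[
F_{w_0}\big(w(\gamma(1))-w(\gamma(0))\big)\le(1+\eta)L_t(\gamma)+C/t .
\]
\end{lemma}
\begin{proof}
It suffices to treat finitely many covectors $\xi=\iota_V\om_W$ with $F^*(\xi)=1$. For each of them we find a function $\xi\cdot w+O(1/t)$ which is $(1+C\eta)$-Lipschitz on $f^{-1}(\mathcal U)$. In type $A_1$ the function $\xi\cdot w$ works, by Theorem \ref{point}(1) and (2).

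In type $A_2$, let $\Lambda=\Lambda_j(V)$. Let $v(x)$ be the infimum of $\int(\B_j+\Lambda\,ds)$ over polygonal paths from $0$ to $x$. It is finite by the formula for $\Lambda_j$, and $|dv-\B_j|\le\Lambda$ almost everywhere. Choose a disc outside which $|\B_j|\le\eta$. Choose a compactly supported $(\Lambda+\eta)$-Lipschitz function $g\ge0$ with $g\ge|v|$ on this disc. Then $v_j=\max(\min(v,g),-g)$ has compact support, and $|dv_j-\B_j|\le\Lambda+2\eta$ on $\C$.

Consider $h_t=\xi\cdot w+t^{-1}\sum_jv_j(x_j)$ over $w_0$. In case (1) of Theorem \ref{point} the differential of the second term is negligible, by \eqref{FS}. In case (2) it vanishes. In case (3) we have $dh_t=\xi(\vartheta)+t^{-1}(dv_j-\B_j)$, so that
\[
|dh_t|^2_{\om(t)/t}\le(1+o(1))\Big(|\xi|^2+\frac{|dv_j-\B_j|^2}{\mu_j(y_j')}\Big)\le1+C\eta
\]
by \eqref{mu}. Thus $|dh_t|\le1+C\eta$ in all cases, if $|z|$ is small. All the data depend continuously on the base point, so the bound persists for $w$ near $w_0$.
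\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{A}]
We have $d_\infty\le d_\KE$. By Proposition \ref{collapse} and Lemma \ref{upper}, and by mollifying $u$, the endpoints of a smooth path in $W^\circ$ are at $d_\infty$-distance at most its $F$-length. Hence $d_\infty\le d_{\om_0}$.

For the converse, let $Y_0$ be the union of $P$ and of the curves of large type. It has finitely many connected components, say $k$, each of $d_{\om_0}$-diameter zero. If $p\notin Y_0$ and $c$ is small, then $c\min(d_\KE(p,\cdot),c)$ is $1$-Lipschitz for $d_\KE$ and for $F$, hence for $d_{\om_0}$. So $d_{\om_0}(p,q)>0$ for all $q\ne p$.

Fix $\eta>0$. We claim that each $p\notin Y_0$ has a neighbourhood over which all paths satisfy
\begin{equation}\label{loc}
d_{\om_0}(\gamma(0),\gamma(1))\le(1+\eta)L_t(\gamma)+o(1),
\end{equation}
uniformly in $\gamma$. For regular $p$ this follows from Gill's theorem. For $p\in W^\circ$, take any $\eta'>0$. If $\gamma$ avoids $\{|z|\le\eta'\}$, Gill's theorem applies again. Otherwise it applies before the first visit to this set and after the last one. Between these two times we use Lemma \ref{lower} and the continuity of $F$. Joining the two intermediate points to $W$ costs $C\eta'$, and this proves \eqref{loc}.

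Choose disjoint open neighbourhoods $\mathcal U_1,\dots,\mathcal U_k$ of the components of $Y_0$, of $d_{\om_0}$-diameter at most $\eta$. Let $K$ be the complement of their union. By compactness there is $\ell\in(0,\eta]$ such that every closed $d_{\om_0}$-ball of radius $\ell$ centred in $K$ lies in one of finitely many neighbourhoods where \eqref{loc} holds.

Cut a path over $K$ each time it has moved by $\ell$ for $d_{\om_0}$. For large $t$, each complete piece has $L_t\ge(1-2\eta)\ell$. So the whole path has $L_t\ge(1-2\eta)(d_{\om_0}(\gamma(0),\gamma(1))-\eta)$.

From an arbitrary path, remove successively the part between the first and last visits to each $\overline{\mathcal U_i}$ that it meets. At most $k+1$ paths over $K$ remain. Hence $d_t\ge(1-2\eta)(d_{\om_0}-(2k+1)\eta)$ for large $t$, and so $d_\infty=d_{\om_0}$.

If $X^\circ=X$, the convergence is uniform on $X\times X$, which implies Gromov-Hausdorff convergence.
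\end{proof}

Almost minimizing paths between nearby points of $W^\circ$ stay over the neighbourhood of Lemma \ref{lower}. So in types $A_1$ and $A_2$, the distance $d_{\om_0}$ induces exactly the length element $F$ on $W^\circ$.

\begin{proof}[Proof of Theorem \ref{B}]
By definition, $d_{\om_0}=d_\KE$ if and only if $F$ is the norm of $\om_W$ on every $W^\circ$. This means that there is no curve of large type and that all the $\Lambda_j$ vanish, that is, all the $T_C(V)$ vanish in type $A_2$.

There is a $1$-Lipschitz surjection from $(Y,d_\KE)$ onto the limit. A $1$-Lipschitz surjection of a compact metric space onto itself is an isometry \cite[Theorem 1.6.15]{BBI}. So the limit is isometric to $(Y,d_\KE)$ only if $d_{\om_0}=d_\KE$. Together with Theorem \ref{A} and Lemma \ref{generic}, this proves everything except the homeomorphism in (2).

If no curve has large type, then $Y_0=P$ is finite. For $p\ne q$, choose $0<r_1<r_2<d_\KE(p,q)$ such that $\{r_1\le d_\KE(p,\cdot)\le r_2\}$ avoids $P$. A small multiple of $\min(\max(d_\KE(p,\cdot),r_1),r_2)$ is $1$-Lipschitz for $d_{\om_0}$, so $d_{\om_0}(p,q)>0$. Thus $d_{\om_0}$ is a continuous distance on the compact space $Y$, and it induces the same topology.
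\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
For $k=1,2,3$, consider the quintic surface
\[
X_0^3X_1X_2+X_0^{4-k}X_3^{k+1}+Q(X_1,X_2,X_3)=0
\]
in $\mathbb P^3$, with $Q$ general. By Bertini's theorem its only singular point is $[1:0:0:0]$, which has type $A_k$. Its canonical bundle is $\mathcal O(1)$. Let $S$ be its minimal resolution and let $\Sigma$ be a curve of genus at least two. Then $X=\Sigma\times S$ is a minimal threefold of general type, whose canonical model is an orbifold with one singular curve, of type $A_k$. So all three behaviours occur.

Take $k=2$ and K\"ahler forms $\om_\Sigma$, $\om_S$. Let $\theta_j\ge0$ be a $(1,1)$-form on $S$ which is nonzero on $C_j$ and vanishes near the other curve. Let $g_1,g_2$ be positive functions on $\Sigma$ whose differentials are independent at some point $w$. Set $\om_0=\om_\Sigma+\om_S+g_1\theta_1+g_2\theta_2$. Then $T_{C_j}(V)=dg_j(V)\,\theta_j|_{C_j}$. So at $w$,
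\[
F^*(\iota_V\om_W)^2=|V|^2+\max\big(\kappa_1\,dg_1(V)^2,\ \kappa_2\,dg_2(V)^2\big),\qquad\kappa_1,\kappa_2>0 .
\]
This is not a quadratic form. The result follows from Theorem \ref{B}(2) and the remark after the proof of Theorem \ref{A}.
\end{proof}

\end{document}
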